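\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\newtheorem{defn}[equation]{Definition}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\CP{\mathbb P}
\newcommand\M{\mathscr M}
\newcommand\X{\mathscr X}
\newcommand\J{\mathscr J}
\newcommand\D{\mathcal D}
\newcommand\V{\mathcal V}
\newcommand\E{\mathcal E}
\newcommand\F{\mathcal F}
\newcommand\Hc{\mathcal H}
\newcommand\eps{\varepsilon}
\newcommand\an{\mathrm{an}}
\newcommand\na{\mathrm{na}}
\newcommand\rf{\mathrm{ref}}
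\newcommand\vol{\widehat{\mathrm{vol}}}
\DeclareMathOperator{\CPSH}{CPSH}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\xdiv}{div}

\title{The Monge-Ampère equation on Berkovich spaces over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $X$ be a regular projective arithmetic variety of relative dimension $n$, and $X^{\an}$ its Berkovich analytification over $\Z$. We construct a Monge-Ampère operator of degree $n+1$ on continuous plurisubharmonic metrics over $X^{\an}$, whose masses recover arithmetic intersection numbers.

We then solve the associated Dirichlet problem. Given an ample line bundle, a continuous semi-positive metric on its complex fiber, and a measure on $X^{\an}$ satisfying an integrability condition, there is a unique continuous plurisubharmonic metric with these boundary values and this Monge-Ampère measure. Finally, we identify the arithmetic volume of a hermitian line bundle with the mass of a Green metric.
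\end{abstract}
\maketitle

\section*{Introduction}
Much of the strength of pluripotential theory comes from the possibility of prescribing the Monge-Ampère measure of a metric. Over $\C$, this is the content of the theorems of Bedford-Taylor \cite{BT}, Yau \cite{Yau} and Ko\l odziej \cite{Kolo}. Over a non-archimedean field the measure was defined by Chambert-Loir \cite{CL}, and the equation was solved under various hypotheses in \cite{BFJ15}, \cite{BJ}, \cite{FGK}, \cite{Zh26}.

If $X$ is a projective scheme over $\Z$, of relative dimension $n$, its complex, $p$-adic and trivially valued analytifications are the fibers of one compact space $X^{\an}\to\M(\Z)$ \cite{Ber}. Pille-Schneider \cite{PS} introduced plurisubharmonic (psh) metrics over any integral Banach ring, and identified the continuous psh functions on $\M(\Z)$ with the subharmonic functions on this tree. This suggests viewing $\M(\Z)$ as a Riemann surface, with boundary the usual absolute value, and $X^{\an}$ as a manifold of dimension $n+1$, with boundary
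$$\partial X=X(\C)/\text{conjugation}.$$
The Monge-Ampère measures considered so far on $X^{\an}$ have degree $n$. They are taken fiber by fiber in \cite[§4.3]{PS} and \cite{Poi}, and averaged against a chosen measure on $\M(\Z)$ in \cite{Morrow}, so that they do not see the curvature in the arithmetic direction. In this paper we construct the operator of degree $n+1$, and solve the corresponding equation.

We assume throughout that $X$ is integral, regular, projective and flat over $\Z$, with $n\ge1$. We set $X^\circ=X^{\an}\setminus\partial X$, and write $o\in X^\circ$ for the trivial absolute value of the function field of $X$. A hermitian metric $\beta$ on a line bundle extends canonically to a metric $\beta^{\an}$ over $X^{\an}$, see section \ref{sec def}.

\begin{thmA}
To any continuous psh metrics $\phi_0,\dots,\phi_n$ on semi-ample line bundles over $X^{\an}$, one can attach a positive Radon measure $dd^c\phi_0\wedge\dots\wedge dd^c\phi_n$ on $X^\circ$. This operator is symmetric, multi-additive, local, continuous under uniform convergence, and satisfies integration by parts. If $\overline L_i=(L_i,\beta_i)$ are ample hermitian line bundles, then
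$$dd^c\beta_0^{\an}\wedge\dots\wedge dd^c\beta_n^{\an}=(\overline L_0\cdots\overline L_n)\,\delta_o.$$
\end{thmA}

We write $\MA(\phi)=(dd^c\phi)^{n+1}$. The space $X^\circ$ is the union of its archimedean part $\partial X\times(0,1)$ and of its non-archimedean part $X^{\na}$, on which there is a log discrepancy function $A$. We call a finite positive Borel measure $\mu$ on $X^\circ$ \emph{admissible} if it has an $L^r$ density on the archimedean part for some $r>1$, and if
$$\int_{X^{\na}}A^{n+3}\,d\mu<\infty.$$
The second condition holds for finite sums of Dirac masses at divisorial points, and for measures carried by compact simplices of monomial valuations. It also allows $\mu$ to charge the trivially valued fiber and all the $p$-adic branches at once. Our main result is the following Calabi-Yau theorem over $\Z$.

\begin{thmB}
Let $L$ be an ample line bundle on $X$, let $\beta$ be a continuous, conjugation-invariant psh metric on $L_\C$, and let $\mu$ be an admissible measure. There exists a unique continuous psh metric $\phi$ on $L^{\an}$ such that
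$$\MA(\phi)=\mu\ \text{ on }X^\circ,\qquad \phi=\beta\ \text{ on }\partial X.$$
Moreover, if two continuous psh metrics on $L^{\an}$ satisfy $\MA(\phi)\le\MA(\psi)$ on $X^\circ$ and $\psi\le\phi$ on $\partial X$, then $\psi\le\phi$ on $X^{\an}$.
\end{thmB}

The equation does not split into one equation for each place. The branches of $X^{\an}$ meet along the trivially valued fiber, where the Monge-Ampère masses are global heights, and the solutions depend on the lattices $H^0(X,kL)$. This is already visible when $\mu$ is a multiple of $\delta_o$.

\begin{thmC}
Let $(L,\beta)$ be as in theorem B and $t\in\R$. Let $G_t$ be the supremum of the continuous psh metrics $\phi$ with $\phi\le\beta$ on $\partial X$ and $\phi(o)\le t$. Then $G_t$ is continuous and psh, has boundary values $\beta$, and
$$\MA(G_t)=\vol(L,\beta-t)\,\delta_o,$$
where $\vol$ denotes the arithmetic volume.
\end{thmC}

Let us indicate the origin of the methods. The operator is built from an arithmetic version of the dictionary between Fubini-Study metrics and test configurations \cite{BHJ}, \cite{BJ}. Existence follows the variational method of \cite{BBGZ}, \cite{BFJ15}, combined with a capacity estimate in the manner of \cite{Kolo}. Uniqueness follows the argument of B\l ocki \cite{Blo}, used over non-archimedean fields in \cite{YZ}.

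The variational method requires the continuity and the orthogonality of psh envelopes. We deduce orthogonality from Yuan's arithmetic Siu inequality \cite{Yuan}, in the spirit of \cite{BDPP}, \cite{Ch11}. Over fields, continuity was obtained from multiplier ideals in \cite{BFJ16}, and from the test ideals of \cite{BMP} in \cite{FGK}, assuming resolution of singularities; see \cite{Wu}, \cite{FHX} for singular varieties. These ideals give no control on the archimedean size of sections. We recover it by differentiating integral sections, and by a rounding argument of the kind used in \cite{Zh95}. Over a local field, Taylor coefficients are used in a related way by Zhang \cite[§3.2]{Zh26}.

Regularity of $X$ is needed for the test ideals and for the function $A$; no resolution of singularities in mixed characteristic is used. We do not expect the exponent $n+3$ to be optimal.

\textbf{Notation and conventions.} Line bundles and metrics are written additively, the norm of a section $s$ for the metric $\phi$ being $|s|e^{-\phi}$. On complex manifolds, $dd^c=\frac i\pi\partial\bar\partial$. Hermitian metrics are continuous and conjugation-invariant, and a section is \emph{small} if its sup norm is at most $1$. We write $u^*$ for the upper semi-continuous (usc) regularization of $u$ on $X^{\an}$. Measures on $X^\circ$ converge against compactly supported continuous functions.

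\textbf{Organization of the paper.} Section \ref{sec Berko} collects the facts we need on $X^{\an}$. In section \ref{sec MA} we prove theorem A and a comparison principle. Section \ref{sec env} deals with envelopes. Theorem B is proved in section \ref{sec Dir}, and theorem C in section \ref{sec vol}.

\section{Berkovich spaces over the integers}\label{sec Berko}
\subsection{Definitions}\label{sec def}
A point $x\in X^{\an}$ is an absolute value on a residue field of $X$, bounded on $\Z$ by the usual one. The space $X^{\an}$ is compact, and it is metrizable since the coordinate rings of $X$ are countable. Consider the continuous function
$$\eps=\frac{\log^+|2|}{\log 2}:X^{\an}\to[0,1].$$
Then $\partial X=\{\eps=1\}$ and $X^{\na}=\{\eps=0\}$. The set $\{\eps>0\}$ is identified with $\partial X\times(0,1]$, the pair $(z,\eps)$ standing for $f\mapsto|f(z)|^\eps$. Densities on this set are taken with respect to $dV\,d\eps$, where $dV$ is a smooth volume form on $X(\C)$.

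We write $Y_0\subset X^{\na}$ for the fiber over the trivial absolute value of $\Z$, and $Y_p=Y_0\cup\{|p|<1\}$ for $p$ prime. These sets are compact and cover $X^{\na}$, and $Y_p\setminus Y_0$ is open in $X^{\an}$. For $x\in X^{\na}$, the semivaluation $v_x=-\log|\cdot|_x$ has a center on $X$. Trivializing line bundles at the center, we view metrics over $X^{\na}$ as functions, so that $\log|s|(x)=-v_x(s)\le0$ for a global section $s$.

Let $L$ be semi-ample. An \emph{elementary metric} on $L$ is a singular metric
$$\ell=k^{-1}(\log|s|+c),\qquad s\in H^0(X,kL)\setminus\{0\},\quad c\in\R.$$
We call $\ell(o)=c/k$ its \emph{level}. Following \cite{PS}, a Fubini-Study (FS) metric is a finite maximum
\begin{equation}\label{eq FS}
\phi=m^{-1}\max_i(\log|s_i|+c_i),
\end{equation}
where the $s_i\in H^0(X,mL)$ have no common zero on $X$. It is \emph{pure} if all $c_i=0$, and \emph{rational} if all $c_i\in\Q$. The set $\CPSH(L)$ of continuous psh metrics is the closure of the set of FS metrics under uniform convergence. It is convex, and stable under maxima and addition of constants \cite[§2.4]{PS}.

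A \emph{rational DFS metric} is a difference of two rational FS metrics. Those on the trivial bundle form a $\Q$-vector space $\D$ of functions, which is stable under maxima and dense in $\mathcal C^0(X^{\an})$ \cite[§2.3]{PS}. We write $\D_c$ for the subspace of functions with compact support in $X^\circ$. If $f\in\D$ is within $\delta\in\Q_{>0}$ of a continuous function $h$, then
\begin{equation}\label{eq trunc}
f^\delta=\max(f-\delta,0)+\min(f+\delta,0)\in\D
\end{equation}
is within $2\delta$ of $h$ and vanishes wherever $h$ does. Hence $\D_c$ contains cut-off functions and determines Radon measures on $X^\circ$.

If $\beta$ is a hermitian metric on $L$, we let $\beta^{\an}$ be the continuous metric equal to $0$ on $X^{\na}$ and to $\eps\beta$ on $\{\eps>0\}$. An elementary metric is affine in $\eps$, and at most equal to its level on $X^{\na}$. Therefore
\begin{equation}\label{eq level}
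\ell\le\beta\ \text{ on }\partial X\quad\Longrightarrow\quad \ell\le\beta^{\an}+(1-\eps)\,\ell(o)\ \text{ on }X^{\an}.
\end{equation}

We say that $(L,\beta)$ is \emph{ample} if $L$ is ample, $\beta$ is psh, and $H^0(X,kL)$ is spanned by sections of sup norm $<1$ for all large $k$. If $L$ is ample and $\beta$ is psh, then $(L,\beta+a)$ is ample for $a\gg0$, because the section ring is finitely generated.

\begin{lem}\label{lem ample}
If $(L,\beta)$ is ample, then $\beta^{\an}$ is a uniform limit of pure FS metrics.
\end{lem}
\begin{proof}
Passing to a multiple, we may assume that each $H^0(X,kL)$, $k\geq1$, is spanned by the monomials in finitely many sections of $L$ of norm at most $e^{-\eta}$, with $\eta>0$. Let $0<\delta<\eta$. By Demailly's approximation theorem (see \cite[§2.2]{PS}) and Dini's lemma, there are complex sections $t_i$ of some $mL$ such that $m^{-1}\max\log|t_i|$ is within $\delta$ of $\beta$. Write the real and imaginary parts of $t_i^j$ as real combinations of monomials, and round the coefficients to integers. The error has norm at most $j^{O(1)}e^{-\eta jm}$. For large $j$, the resulting sections and the monomials of degree $jm$ define a pure FS metric within $2\delta$ of $\beta^{\an}$.
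\end{proof}

Theorems B and C are unchanged when $L$ is replaced by a multiple. When dealing with the ample line bundle $L$, we thus assume that it embeds $X$ in $\CP^N_\Z$, and that every section of $kL$, $k\ge1$, is a form in the coordinates $Z_0,\dots,Z_N$. We set $\phi_{\rf}=\max_i\log|Z_i|$. A singular metric $u$ on $L$ is \emph{bounded} if $u-\phi_{\rf}$ is.

\subsection{Log discrepancies}
A point $x\in X^{\na}$ is \emph{divisorial} if $v_x=c\ord_E$, where $c\ge0$ and $E$ is a prime divisor on a normal proper birational model $X'$ of $X$. Its log discrepancy is $c(1+\ord_EK_{X'/X})$.

\begin{defn}
For $x\in X^{\na}$, we let $A(x)\in[0,+\infty]$ be the lower limit of the log discrepancies of the divisorial points $y\to x$. Here $y=x$ is allowed, and we require $y\in Y_0$ when $x\in Y_0$.
\end{defn}

Thus $A$ is finite at divisorial points. It is bounded on compact simplices of valuations that are monomial along a simple normal crossing divisor of a regular model, since the log discrepancy is linear in rational weights.

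\begin{lem}\label{lem Izumi}
Let $s\in H^0(X,kL)$ be non-zero, and let $\|s\|$ be its pointwise norm on $X(\C)$ for $k\phi_{\rf}$. Then $\sup\|s\|\ge e^{-C_0k}$, with $C_0$ independent of $s$ and $k$. If moreover $\sup\|s\|\le e^{Bk}$, then:
\begin{enumerate}
\item for each $r<\infty$, the $L^r$ norm of $k^{-1}\log\|s\|$ is bounded in terms of $B$ and $r$;
\item $v_x(s)\le CkA(x)$ for all $x\in X^{\na}$, with $C$ depending only on $B$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $h$ be the height of cycles for $(L,\phi_{\rf})$, which is non-negative on effective cycles. We have
$$h(\xdiv s)=k\,h(X)+\int_{X(\C)}\log\|s\|\,(dd^c\phi_{\rf})^n.$$
This gives the first claim. Under the upper bound, it also shows that $\sup k^{-1}\log\|s\|$ is bounded below on each component of $X(\C)$. Then (1) follows from the compactness of normalized quasi-psh functions \cite[ch.~8]{GZ}.

We also get $h(\xdiv s)\le Ck$. A vertical prime divisor $\Gamma$ over $p$ has height $\deg(\Gamma)\log p$, and the horizontal part of $\xdiv s$ meets each fiber in a scheme of degree $k(L_\Q^n)$. Multiplicities are bounded by degrees. Hence, after increasing $C$, the divisor $\Delta=(Ck)^{-1}\xdiv s$ has multiplicity at most $1$ at every point.

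This implies $\ord_E\Delta\le1+\ord_EK_{X'/X}$ for every $E$. Indeed, the inequality is clear if the center of $E$ has codimension $1$. If it has codimension $e\ge2$, blow it up. The exceptional divisor has coefficient $e-1\ge1$ in the relative canonical divisor and at most $1$ in the pull-back of $\Delta$, and the strict transform of $\Delta$ still has multiplicity at most $1$ at the new center. We conclude by induction, since $E$ is reached after finitely many such blow-ups \cite[lem.~2.22]{Kol}. This proves (2) at divisorial points, and then everywhere by continuity of $x\mapsto v_x(s)$.
\end{proof}

\section{The Monge-Ampère operator}\label{sec MA}
\subsection{Arithmetic test configurations}\label{sec tc}
We first recall some Arakelov theory on a normal projective arithmetic variety $\X$ of dimension $d$, with smooth generic fiber. A hermitian $\Q$-line bundle with psh metric, a multiple of which is generated by small sections, is \emph{nef}. Intersection numbers of differences of nef bundles are symmetric and multilinear, and nef bundles have non-negative heights on effective cycles \cite{Zh95}. If $\overline D$ is a divisor $D$ with Green function $g=-\log\|1_D\|$, then \cite[thm.~4.1]{CLT}
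\begin{equation}\label{eq ind}
\overline D\cdot\overline M_1\cdots\overline M_{d-1}=(\overline M_1\cdots\overline M_{d-1}\,|\,D)+\int_{\X(\C)}g\,c_1(\overline M_1)\cdots c_1(\overline M_{d-1}).
\end{equation}
This is non-negative when $D\ge0$, $g\ge0$ and the $\overline M_i$ are nef.

The volume $\vol(\overline M)$ is the limit of $d!\,k^{-d}\log\#\{\text{small sections of }k\overline M\}$, which exists by \cite{Ch10}. For nef $\overline M$ and $\overline N$ we have
\begin{equation}\label{eq Siu}
\vol(\overline M)=\overline M{}^d,\qquad \vol(\overline M-\overline N)\ge\overline M{}^d-d\,\overline M{}^{d-1}\cdot\overline N.
\end{equation}
See \cite{Yuan} and \cite[§5]{Mor} for smooth metrics; the metrics used below are uniform limits of smooth nef ones.

Let $T$ be the coordinate on $\CP^1_\Z$, and set $\tau=-\log|T|$ on $\CP^1(\C)$. A \emph{model} is a normal integral scheme $\X$ with smooth generic fiber, together with a projective morphism to $X\times\CP^1$ which is an isomorphism outside $\{T=0\}$. For a component $E$ of $\{T=0\}\subset\X$, set $b_E=\ord_E(T)$, and let $x_E\in X^{\na}$ be the restriction of $b_E^{-1}\ord_E$ to the function field of $X$. Restriction lowers the transcendence degree of the residue field by at most one, so $x_E$ is divisorial by Zariski's criterion \cite[lem.~2.22]{Kol}.

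Let $\phi$ be a rational FS metric on a semi-ample line bundle $L$. Raising the sections to a power, we write it as in \eqref{eq FS} with $c_i\in\Z$. On a high enough model, the $s_iT^{-c_i}$ generate $m(L+D_\phi)$ outside $\{T=\infty\}$, for a $\Q$-Cartier divisor $D_\phi$ supported in $\{T=0\}$. If $w$ is a semivaluation on $\X$ with $w(T)=1$, restricting to $x\in X^{\na}$, then $w(s_iT^{-c_i})=v_x(s_i)-c_i$. Hence
\begin{equation}\label{eq dict}
w(D_\phi)=\phi(x),\qquad\text{and in particular}\qquad D_\phi=\sum_Eb_E\,\phi(x_E)\,E.
\end{equation}
Every $x\in X^{\na}$ has such an extension, namely the Gauss extension $w(\sum f_jT^j)=\min_j(v_x(f_j)+j)$.

For $a\in\Z$, we let $[\phi]_a$ be the $\Q$-line bundle $L+D_\phi+a\{T=\infty\}$, endowed with the rotation-invariant metric
$$\Phi(z,T)=\begin{cases}\tau\,\phi(z,1/\tau)&\text{if }\tau\ge1,\\ \phi(z,1)+a(1-\tau)&\text{if }\tau\le1.\end{cases}$$
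By \eqref{eq dict}, $[\phi]_a$ does not depend on the presentation of $\phi$, and it is additive in $(\phi,a)$. It is thus defined for all rational DFS metrics, and \eqref{eq dict} still holds.

\begin{lem}\label{lem tc}
\begin{enumerate}
\item If $\phi$ is a rational FS metric whose terms have level at least $-a$, then $[\phi]_a$ is nef.
\item If $f\in\D$ is non-negative, then $[f]_0$ is an effective divisor with non-negative Green function.
\item Let $\phi$ be a rational DFS metric, $\ell$ an elementary metric on the same bundle, and $p$ zero or prime. If $\ell\le\phi$ at the finitely many points $x_E\in Y_p$, then $\ell\le\phi$ on $Y_p$.
\item Divisorial points are dense in $X^{\na}$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1) we have $c_i+ma\ge0$. The sections $s_iT^{-c_i}$ and $s_iT^{ma}$ generate $m[\phi]_a$, and
$$m\Phi=\max_i\max\big(\log|s_iT^{-c_i}|,\ \log|s_iT^{ma}|+c_i+ma\big).$$
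So the metric is continuous and psh, and these sections are small. Item (2) follows from \eqref{eq dict}.

For (3), write $\ell=k^{-1}(\log|s|+c)$. Taking powers and decreasing $c$ slightly, we may assume that $c\in\Z$ and that $kD_\phi$ is Cartier. By normality, the hypothesis says that $sT^{-c}$ is a regular section of $k(L+D_\phi)$ outside $\{T=\infty\}$, over $\Q$ if $p=0$ and over $\Z_{(p)}$ otherwise. We conclude by evaluating Gauss extensions.

Finally, by \eqref{eq dict} a function in $\D$ vanishing at all divisorial points vanishes on $X^{\na}$. Together with \eqref{eq trunc}, this gives (4).
\end{proof}

\subsection{Proof of theorem A}
\begin{defn}
Let $\phi_0,\dots,\phi_n$ be rational DFS metrics, and $\X$ a model on which all $[\phi_i]_{a_i}$ are defined. We set
$$dd^c\phi_0\wedge\dots\wedge dd^c\phi_n=\sum_Eb_E\,\big([\phi_0]_{a_0}\cdots[\phi_n]_{a_n}\,|\,E\big)\,\delta_{x_E}+\lambda_*\big(\tau\,dd^c\Phi_0\wedge\dots\wedge dd^c\Phi_n\big),$$
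where $\lambda:X(\C)\times\{1<\tau<\infty\}\to X^\circ$ maps $(z,T)$ to $(z,1/\tau)$.
\end{defn}

This does not depend on the $a_i$. It is symmetric and multi-additive, and it is positive on FS metrics by lemma \ref{lem tc}(1). By \eqref{eq ind}, for $f\in\D_c$ we have
\begin{equation}\label{eq int}
\int f\,dd^c\phi_0\wedge\dots\wedge dd^c\phi_n=[f]_0\cdot[\phi_0]_{a_0}\cdots[\phi_n]_{a_n}.
\end{equation}
We thus obtain a Radon measure on $X^\circ$, independent of $\X$. Adding a constant to $\phi_i$ does not change it: $T^{-1}$ trivializes $[1]_0$ outside $\{T=\infty\}$, and has norm $1$ on $\{\tau\ge1\}$.

\begin{lem}\label{lem ibp}
Let $\Theta=dd^c\phi_1\wedge\dots\wedge dd^c\phi_n$, with $\phi_i$ rational DFS metrics, and let $u\in\D$. Then $dd^cu\wedge\Theta$ is supported in the support of $u$, and for all $f\in\D_c$,
\begin{equation}\label{eq ibp}
\int f\,dd^cu\wedge\Theta=\int u\,dd^cf\wedge\Theta.
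\end{equation}
\end{lem}
\begin{proof}
For the first claim, we show that the left-hand side vanishes when $fu=0$. Taking positive and negative parts, we may assume $f,u\ge0$. The archimedean term vanishes, since $u=0$ on the open set $\{f>0\}$. The effective divisors $D_f$ and $D_u$ are disjoint: otherwise, by \eqref{eq dict}, a valuation centered at a common point would give a point $x$ with $f(x)u(x)>0$. The Green function of $[f]_0$ is positive near $D_f(\C)$, so that of $[u]_0$ vanishes there. Hence $[u]_0$ is trivial on each component of $D_f$, and the other terms vanish too.

If $u\in\D_c$, then \eqref{eq ibp} follows from \eqref{eq int}. In general, the first claim allows us to replace $u$ by $\max(\min(u,\chi),-\chi)$, where $\chi\in\D_c$ is non-negative and larger than $|u|$ on the support of $f$.
\end{proof}

We now extend the operator. Write $f\in\D_c$ as a difference $f_1-f_2$ of rational FS metrics, and choose $\chi\in\D_c$ non-negative, with $\chi\ge1$ on the support of $f$. For rational FS metrics, with $\phi_0$ and $\phi_0'$ on the same bundle, lemma \ref{lem ibp} gives
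$$\Big|\int f\,(dd^c\phi_0-dd^c\phi_0')\wedge\Theta\Big|\le\sup|\phi_0-\phi_0'|\int\chi\,dd^c(f_1+f_2)\wedge\Theta.$$
By induction on the number of metrics allowed to vary, $\int f\,dd^c\phi_0\wedge\dots\wedge dd^c\phi_n$ is bounded on uniformly bounded sets of rational FS metrics. The same inequality then shows that it is Lipschitz on such sets. The operator therefore extends by continuity to all continuous psh metrics, with values in positive Radon measures.

Let $\V$ be the space of differences of two continuous psh metrics on a common line bundle, and $\V_c$ the subspace of functions with compact support in $X^\circ$. Passing to the limit, \eqref{eq ibp} holds for $f\in\D_c$, $u\in\V$ and continuous psh $\phi_i$, and $dd^cf\wedge\Theta$ is still supported in the support of $f$. It follows that $dd^cu\wedge\Theta$ vanishes on any open set where $u$ does. In other words, the operator is local.

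If $f\in\V_c$ is the difference of the uniform limits of rational FS metrics $\psi_j$ and $\psi'_j$, then the truncations $(\psi_j-\psi_j')^{\delta_j}$ of \eqref{eq trunc}, for suitable $\delta_j\to0$, are supported in the support of $f$. They are again differences of uniformly convergent rational FS metrics. Hence \eqref{eq ibp} holds for all $f\in\V_c$ and $u\in\V$. Taking $u=1$, we get Stokes' formula:
\begin{equation}\label{eq Stokes}
\int dd^cf\wedge\Theta=0\qquad\text{for }f\in\V_c.
\end{equation}

It remains to prove the formula of theorem A. By lemma \ref{lem ample}, we may assume that the $\beta_i^{\an}$ are pure FS metrics. Then $[\beta_i^{\an}]_0$ is the pull-back of $\overline L_i$ to the model $X\times\CP^1$. The archimedean term vanishes since $\dim X(\C)=n$. The only component is $E=X\times\{0\}$, with $b_E=1$, $x_E=o$ and height $\overline L_0\cdots\overline L_n$. This proves theorem A.

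\subsection{The comparison principle}
From now on, $\Theta$ denotes a product of factors $dd^c\phi_i$ with $\phi_i$ continuous psh, of the appropriate degree.

\begin{prop}\label{prop comp}
Let $\phi,\psi$ be continuous psh metrics on the same bundle, with $\psi\le\phi$ on $\partial X$. For $1\le j\le n+1$,
$$\int_{\{\phi<\psi\}}(dd^c\psi)^j\wedge\Theta\le\int_{\{\phi<\psi\}}(dd^c\phi)^j\wedge\Theta.$$
\end{prop}
\begin{proof}
Let $\theta=\max(\phi,\psi-\delta)$ with $\delta>0$. The function $\theta-\phi$ has compact support in $\{\phi<\psi\}\subset X^\circ$. By locality and \eqref{eq Stokes}, the measures $(dd^c\theta)^j\wedge\Theta$ and $(dd^c\phi)^j\wedge\Theta$ have the same mass on this set. The first one equals $(dd^c\psi)^j\wedge\Theta$ on $\{\phi<\psi-\delta\}$, and we let $\delta\to0$.
\end{proof}

\begin{cor}\label{cor Hodge}
For $u\in\V_c$, we have $\int u\,dd^cu\wedge\Theta\le0$. If equality holds, then $\int u\,dd^cw\wedge\Theta=0$ for all $w\in\V$.
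\end{cor}
\begin{proof}
The case $j=1$ gives $\int_{\{u>t\}}dd^cu\wedge\Theta\le0$ for $t>0$. Integrating in $t$, and doing the same for $-u$, we get the inequality. In case of equality, the Cauchy-Schwarz inequality gives $\int f\,dd^cu\wedge\Theta=0$ for all $f\in\V_c$. Thus $dd^cu\wedge\Theta=0$, and we apply \eqref{eq ibp}.
\end{proof}

\section{Envelopes}\label{sec env}
In the rest of the paper, $L$ is ample. For a continuous metric $g$ on $L^{\an}$, we let $P(g)$ be the supremum of the elementary metrics $\ell\le g$. It is also the supremum of the FS metrics below $g$, or of the continuous psh metrics below $g$. It is bounded and lower semi-continuous, and $P$ is $1$-Lipschitz for the uniform distance. This section is devoted to the following tool.

\begin{theo}\label{theo env}
We have $P(g)\in\CPSH(L)$, and $\MA(P(g))$ is supported in $\{P(g)=g\}$.
\end{theo}

\subsection{Regularization along the branches}
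Let $p$ be zero or a prime, and $\Lambda=\Q$ or $\Z_{(p)}$ accordingly. To each effective $\Q$-divisor $\Delta$ on $X_\Lambda$ one can attach a coherent ideal $\J(\Delta)$, such that:
\begin{enumerate}
\item[(J1)] if $k\Delta$ is integral, then $\mathcal O(-k\Delta)\subset\J(k\Delta)\subset\J(\Delta)^k$;
\item[(J2)] $\ord_E\J(\Delta)\ge\ord_E\Delta-1-\ord_EK_{X'/X}$ for each prime divisor $E$ on a normal proper birational model $X'$ of $X_\Lambda$;
\item[(J3)] there is $m_0$ such that $\J(\Delta)\otimes(m+m_0)L$ is globally generated whenever $m\geq 1$ and $\Delta\sim_\Q mL$.
\end{enumerate}
For $p=0$ this is the multiplier ideal \cite[ch.~9]{Laz}. For $p>0$ it is the test ideal of \cite{BMP}. The second inclusion in (J1) is the subadditivity in \cite[thm.~B]{BMP}, and the first holds because $X$ is regular (\cite{MS} and the unification statement of the same theorem). Property (J3) is the effective global generation in that theorem, with $(m_0-n)L-K_X$ ample. Finally, $\J(\Delta)$ is defined as the image of a trace map from any large enough alteration, and (J2) follows by choosing one that dominates $X'$.

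We say that $x\in Y_p$ has \emph{defect at most $a$} if $v_x(\J(\Delta))\ge v_x(\Delta)-a$ for all $\Delta$. By (J2) and continuity, a point with $A(x)<\infty$ has defect at most $A(x)$. The next lemma is the usual Demailly-type regularization, compare \cite{BFJ16}.

\begin{lem}\label{lem reg}
Let $u$ be a bounded supremum of elementary metrics. There are a constant $C$ and, for each $m\ge1$, a finite maximum $u_m$ of elementary metrics, such that $u\le u_m+C/m$ on $Y_p$, and
$$u_m(x)\le u(x)+\frac{C+a}m$$
at every $x\in Y_p$ of defect at most $a$. In particular, $u_m$ is finite and continuous on $Y_p$.
\end{lem}
\begin{proof}
Let $|u|<B$ on $Y_p$. The metrics $k^{-1}(\log|s|+c)$ of the family have level at most $B$, and those of level $<-B$ do not contribute on $Y_p$, so we discard them. For $j\in\Z$, let $I_j$ be the sum of the ideals $\J(\frac mk\xdiv s)$ over the members with $\lfloor mc/k\rfloor=j$. Finitely many $j$ occur. By (J3), $I_j\otimes(m+m_0)L$ is generated by finitely many sections, which are integral after multiplication by units of $\Lambda$. They define a maximum $u_m$ of elementary metrics with
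$$(m+m_0)\,u_m(x)=\max_j\big(j-v_x(I_j)\big)\qquad\text{for }x\in Y_p.$$
This is at least $mu(x)-1$ by (J1), and at most $mu(x)+a$ if $x$ has defect at most $a$.
\end{proof}

The following Schwarz lemma controls all the branches at once near the trivially valued fiber.

\begin{lem}\label{lem Schwarz}
Let $u$ be a bounded supremum of elementary metrics, and $h$ a continuous function on $Y_0$. If $u\le h$ on $Y_0$, then $u^*\le h$ on $Y_0$.
\end{lem}
\begin{proof}
By density, we may assume that $h$ is the restriction of a rational DFS metric $\psi$ on $L$. We have $u\le\psi+C$ on $X^{\an}$ for some $C>0$. Let $\ell=k^{-1}(\log|s|+c)\le u$ be elementary.

Choose an integer $D\ge1$ such that $\log|D|\le-C$ at all the points $x_E\notin Y_0$ attached to $\psi$. The elementary metric $\ell+\log|D|$ is at most $\psi$ at every $x_E$, hence on $X^{\na}$ by lemma \ref{lem tc}(3).

We turn to the archimedean part. By \eqref{eq level}, there is an integer $a$ such that $\ell\le\psi$ on $\{\eps\le1/2\}$ whenever $\ell$ has level $<-a$. Assume that the level is at least $-a$. As before, we may take $c\in\Z$ and $k$ divisible. Then $\sigma=sT^{-c}$ is a regular section of $k[\psi]_a$ over $\X_\Q$, because $\ell\le\psi$ on $Y_0$. For $\tau\ge1$,
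$$k^{-1}\log\|\sigma\|=\tau\,(\ell-\psi)(z,1/\tau).$$
This is at most $2C$ on the open set $\{1<\tau<2\}$, which meets every component of $\X(\C)$. By compactness of normalized quasi-psh functions, $k^{-1}\log\|\sigma\|\le C'$ on $\X(\C)$, with $C'>0$ independent of $\ell$. Thus $\ell\le\psi+C'\eps$.

Altogether $u\le\psi+C'\eps+\log^+|D|^{-1}$ on $\{\eps\le1/2\}$. The error term is continuous near $Y_0$ and vanishes on $Y_0$.
\end{proof}

\begin{cor}\label{cor negl}
If $u$ is a bounded supremum of elementary metrics and $\mu$ is admissible, then $u^*=u$ $\mu$-almost everywhere.
\end{cor}
\begin{proof}
On the archimedean part, $\tau u(z,1/\tau)$ is a supremum of psh metrics, so $u^*=u$ Lebesgue-almost everywhere. Let $x\in X^{\na}$ with $A(x)<\infty$. Apply lemma \ref{lem reg} with $p=0$ if $x\in Y_0$, and otherwise with the prime $p$ such that $x\in Y_p$. We get $u^*(x)\le u_m(x)+C/m$, by lemma \ref{lem Schwarz} in the first case, and because $Y_p\setminus Y_0$ is open in the second. Letting $m\to\infty$ gives $u^*(x)\le u(x)$.
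\end{proof}

\subsection{Derivatives of integral sections}\label{sec der}
In this subsection and the next, we view metrics on $kL$ as functions by subtracting $k\phi_{\rf}$.

After renumbering the coordinates, consider forms $F_1,\dots,F_{N-n}\in\Z[Z]$ vanishing on $X$, the square matrix $M=(\partial F_i/\partial Z_j)_{j>n}$, and the form $J=Z_0\det M$. If $U=X_\Q\cap\{J\ne0\}$ is non-empty, we call it a \emph{chart}. The functions $z_i=Z_i/Z_0$, $1\le i\le n$, are then étale coordinates on $U$. As $X_\Q$ is smooth, it is covered by finitely many charts, which we fix.

Given a chart, introduce variables $y=(y_1,\dots,y_n)$ and $e=(e_{n+1},\dots,e_N)$. Taylor's formula gives
$$F\big(Z+(0,J^2y,Je)\big)-F(Z)=JMe+J^2Q=JM\big(e+Z_0\,\mathrm{adj}(M)\,Q\big),$$
where the entries of $Q$ lie in the ideal $(y)+(e)^2$ of $\Z[Z,y,e]$. The equation $e=-Z_0\,\mathrm{adj}(M)\,Q$ has a unique solution $e(y)$ with entries in $(y)\Z[Z][[y]]$. By the method of majorants, the coefficient of $y^\alpha$ in
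$$Z(y):=Z+(0,J^2y,Je(y))$$
consists of polynomials whose coefficients have $\ell^1$ norm at most $C^{|\alpha|}$.

For a form $s$ of degree $k$, write $s(Z(y))=\sum_\alpha s_\alpha y^\alpha$. Set $l=2\deg J-1$. Giving $y$ the weight $-l$ and $e$ the weight $1-\deg J$, we see that $s_\alpha$ is an integral form of degree $k+l|\alpha|$. Over $U$, the point $Z(y)$ is the formal point of $X$ with coordinates $z+J^2y/Z_0$. Hence
\begin{equation}\label{eq Taylor}
s_\alpha=Z_0^k\,(J^2/Z_0)^{|\alpha|}\,\frac{1}{\alpha!}\,\partial_z^\alpha(s/Z_0^k)\qquad\text{on }U.
\end{equation}
In particular, if $s$ vanishes on $X$, then so do all the $s_\alpha$. They are therefore defined for sections $s\in H^0(X,kL)$.

\begin{lem}\label{lem der}
Let $g$ be a rational DFS metric on $L$, $u=P(g)$ and $\delta>0$. There is $R>0$ such that for every elementary metric $k^{-1}(\log|s|+c)\le g$, every chart and every $\alpha$,
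$$\log|s_\alpha|+c-R|\alpha|\le k(u+\delta)\qquad\text{on }X^{\an}.$$
\end{lem}
\begin{proof}
Represent $x\in X^{\an}$ by $\xi\in\Omega^{N+1}$ with $\max|\xi_i|=1$, where $\Omega$ is complete, algebraically closed and non-trivially valued. For $y\in\Omega^n$ with $\max|y_i|\le r$ and $r$ small, $Z(y)$ converges at $\xi$ to a point $\xi(y)$ of the cone over $X$. Moreover $\max|\xi_i(y)-\xi_i|\le C'r$. The constant $C'$ and the bound on $r$ do not depend on $x$, since only the triangle inequality is used.

On the cone, $g$ is a linear combination of two functions of the form $\log\max_ie^{c_i}|s_i|$. These maxima are bounded below uniformly in $\xi$, by compactness of $X^{\an}$, and they vary by $O(r)$ between $\xi$ and $\xi(y)$. We may therefore fix $r=e^{-R_0}$, independent of $x$, such that $\log|s(\xi(y))|+c\le k(g(x)+\delta/4)$. Cauchy's inequalities give
\begin{equation}\label{eq Cauchy}
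\log|s_\alpha|+c\le k(g+\delta/4)+R_0|\alpha|\qquad\text{on }X^{\an}.
\end{equation}
Let $|g|\le B$, so that $|u|\le B$, and choose $\eta>0$ with $\eta(R_0+lB)\le\delta/4$. Set $k'=k+l|\alpha|$.

If $|\alpha|\le\eta k$, then \eqref{eq Cauchy} gives $\log|s_\alpha|+c-k\delta/2\le k'g$. By definition of $u$, the left-hand side is then at most $k'u\le k(u+\delta/2)$. If $|\alpha|>\eta k$, the claim follows directly from \eqref{eq Cauchy}, with $R=R_0+2B/\eta$.
\end{proof}

\subsection{Continuity}
We prove the first part of theorem \ref{theo env}. By density we may assume that $g$ is a rational DFS metric. By Dini's lemma, it is enough to show that $u=P(g)$ is continuous. We fix $\delta>0$, and $R$ as in lemma \ref{lem der}.

\emph{Step 1: the archimedean part.} Let $z_0\in X(\C)$ lie in a given chart, and let $\eps_0>0$. For $\eps\ge\eps_0$ and complex $y$ with $\max|y_i|\le\frac12e^{-R/\eps_0}$, we sum the series $\sum s_\alpha y^\alpha$ at $z_0$, using lemma \ref{lem der} at the point $(z_0,\eps)$. The points $\xi(y)$ cover a neighbourhood of $z_0$. Hence there is a neighbourhood on which every elementary $\ell\le g$ satisfies
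$$\ell(z,\eps)\le u(z_0,\eps)+2\delta+k^{-1}n\log2.$$
Replacing $s$ by its powers removes the last term, so that $u(z,\eps)\le u(z_0,\eps)+2\delta$. The function $u(z_0,\cdot)$ is convex and bounded on $(0,1]$, hence usc. Thus $u$ is usc, and therefore continuous, on $\{\eps>0\}$.

\emph{Step 2: the trivially valued fiber.} Let $x\in Y_0$, and choose a chart $U$ containing its center. For $f\in\mathcal O(U)$, set
$$w(f)=\min_\alpha\big(v_x(\partial_z^\alpha f)+R|\alpha|\big).$$
This is the Gauss valuation of the Taylor series of $f$. It is a valuation, non-negative on $\mathcal O(U)$, and defines a point $x'\in Y_0$. Since $w\le v_x$ on $\mathcal O(U)$, every elementary metric satisfies $\ell(x)\le\ell(x')$. By \eqref{eq Taylor} and lemma \ref{lem der}, we have $u(x')\le u(x)+\delta$.

We claim that $x'$ has defect at most $nR$, for $p=0$. We have $w(f^{-1}\partial f/\partial z_i)\ge-R$ for all non-zero regular $f$, hence for all non-zero rational $f$. Let $\pi:X'\to X_\Q$ be a log resolution of $\Delta$. Choose étale coordinates $t_1,\dots,t_n$ at the center of $w$ on $X'$, such that $\pi^*\Delta$ is locally supported in $\{t_1\cdots t_n=0\}$. The determinant of the matrix $(t_j^{-1}\partial t_j/\partial z_i)$ has valuation at least $-nR$, which means that
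$$w(K_{X'/X})+w(t_1\cdots t_n)\le nR.$$
As $\J(\Delta)=\pi_*\mathcal O(K_{X'/X}-\lfloor\pi^*\Delta\rfloor)$, we get $w(\J(\Delta))\ge w(\Delta)-nR$, as claimed.

Lemma \ref{lem reg} now gives, for all $x\in Y_0$,
$$u(x)-\frac Cm\le u_m(x)\le u_m(x')\le u(x)+\delta+\frac{C+nR}m.$$
Since $\delta$ is arbitrary, the restriction of $u$ to $Y_0$ is continuous. By lemma \ref{lem Schwarz}, $u^*=u$ on $Y_0$. Hence $u$ is continuous on $X^{\an}$ at every point of $Y_0$.

\emph{Step 3: from $p$-adic to global bounds.} Fix a prime $p$. By step 2 and Dini's lemma, there is an FS metric $\psi=m^{-1}\max(\log|s_i|+c_i)\le g$, with $c_i\in\Z$, such that $u\le\psi+\delta$ on $Y_0$. Adding terms of very negative level, we may assume that the $s_i$ span $H^0(X,mL)$. We claim that for every elementary metric $\ell=k^{-1}(\log|s|+c)$,
\begin{equation}\label{eq glob}
\ell\le\psi\text{ on }Y_0\quad\text{and}\quad\ell\le g\text{ on }Y_p\qquad\Longrightarrow\qquad\ell\le u\text{ on }Y_p.
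\end{equation}

We may assume that $c\in\Z$ and that $m$ divides $k$. Let $\mathcal A$ be the graded $\Q[T]$-algebra generated by the $s_iT^{-c_i}$. Then $\sigma=sT^{-c}$ lies in $\mathcal A[T^{-1}]$. It is a regular section of $k(L+D_\psi)$ on $\X_\Q\setminus\{T=\infty\}$, and this bundle is the pull-back of $\mathcal O(k/m)$ by a proper surjective morphism to $\mathrm{Proj}\,\mathcal A$. Hence $\sigma$ is integral over $\mathcal A$, and there is an integer $e$ such that $T^e\sigma^j\in\mathcal A$ for all $j\ge1$.

Taking homogeneous parts in $T$, we obtain $s^j=\sum_{\nu=1}^rq_\nu M_\nu$, with $q_\nu\in\Q$, where the $M_\nu$ are monomials in the $s_i$ whose total weight $\sum c_i$ is at least $jc-e$. Thus
$$\log|M_\nu|+jc-e\le jk\psi\le jkg\qquad\text{on }X^{\an}.$$
We may take the $M_\nu$ linearly independent, so that $r=O(j^n)$. Choose an integer $D$ prime to $p$ such that all $Dq_\nu$ lie in $\Z[1/p]$. Writing $\{\cdot\}$ for the fractional part, consider the integral section
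$$t=Ds^j-\sum_\nu\lfloor Dq_\nu\rfloor M_\nu=\sum_\nu\{Dq_\nu\}M_\nu.$$
It satisfies $\log|t|+jc-e-\log r\le jkg$ on all of $X^{\an}$. On $Y_p$ this follows from the first expression. Elsewhere it follows from the second, whose coefficients have absolute value at most $1$ there.

By definition of $u$, the bounds for $t$ and the $M_\nu$ hold with $u$ in place of $g$. On $Y_p$ we have $|s^j|\le\max(|t|,\max_\nu|M_\nu|)$, hence $jk\ell-e-\log r\le jku$. Letting $j\to\infty$ proves \eqref{eq glob}.

\emph{Step 4: the $p$-adic branch.} The metric $u^*$ is a decreasing limit of continuous metrics below $g$, and $u^*\le\psi+\delta$ on $Y_0$. By Dini's lemma, there is a continuous $g'$ with $u\le g'\le g$, and $g'\le\psi+2\delta$ on $Y_0$. Choose a rational DFS metric $g''$ with $g'+\delta\le g''\le g'+2\delta$.

Apply lemma \ref{lem reg} on $Y_p$. For $m$ large, $u_m\le g''$ at the finitely many divisorial points $x_E\in Y_p$ attached to $g''$, hence on $Y_p$ by lemma \ref{lem tc}(3). Each term of $u_m-4\delta$ then satisfies the hypotheses of \eqref{eq glob}. Therefore
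$$u-C/m\le u_m\le u+4\delta\qquad\text{on }Y_p.$$
Since $\delta$ is arbitrary, $u$ is continuous on the open set $Y_p\setminus Y_0$. With steps 1 and 2, this proves that $u$ is continuous on $X^{\an}$.

\subsection{Orthogonality}
For a continuous metric $\phi$ on $L$ and $a\in\Z$, let $S_k(\phi,a)$ be the set of sums $\sum_{c\ge-ka}s_cT^{-c}$, indexed by integers, with $s_c\in H^0(X,kL)$ and $\log|s_c|+c\le k\phi$ on $X^{\an}$ for all $c$.

\begin{lem}\label{lem small}
Let $\phi$ be a rational DFS metric on $L$ and $\delta\in\Q_{>0}$. For $k$ large and divisible, every small section of $k[\phi]_a$ lies in $S_k(\phi,a)$, and every element of $S_k(\phi,a)$ is a small section of $k[\phi+\delta]_a$.
\end{lem}
\begin{proof}
A section of $k[\phi]_a$ is a Laurent polynomial $\sum_{c\ge-ka}s_cT^{-c}$. Evaluating Gauss extensions gives $\log|s_c|+c\le k\phi$ on $X^{\na}$. If the section is small, Cauchy's inequalities in $T$ give the same bound on $\{\eps>0\}$.

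Conversely, each term of an element of $S_k(\phi,a)$ is a small section of $k[\phi]_a$; on $\{\tau\le1\}$ this uses $c\ge-ka$. There are $O(k)$ non-zero terms, since $c\le k\phi(o)$. As $[\delta]_0$ is effective with Green function at least $\delta$, the second claim follows.
\end{proof}

We now prove the second part of theorem \ref{theo env}. Let $u=P(g)$, and let $f\in\D_c$ satisfy $0\le f\le g-u$. It is enough to show that $\int f\MA(u)=0$.

Write $f=f_1-f_2$ with $f_i$ rational FS metrics, and fix a rational FS metric $\theta\ge g+1$. Choose $\eps_0<1$ such that $f$ is supported in $\{\eps<\eps_0\}$. Fix $a$ so large that $[f_1]_a$, $[f_2]_a$ and $[\theta]_a$ are nef, and that every elementary $\ell\le g$ of level $<-a$ satisfies $\ell<u-1$ on $\{\eps\le\eps_0\}$. This is possible by \eqref{eq level}.

Let $\delta,t\in(0,1/2)$ be rational, and choose a rational FS metric $\psi$ with $u-\delta\le\psi\le u$. Deleting its terms of level $<-a$ yields $\psi'\le\psi$, equal to $\psi$ on $\{\eps\le\eps_0\}$. It is finite on $X^{\na}$, so it is still an FS metric, and $[\psi']_a$ is nef.

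If $\ell\le\psi'+tf$ is elementary, then $\ell\le g$, hence $\ell\le u$. Thus $\ell\le\psi'+\delta$ on the support of $f$, and $\ell\le\psi'$ elsewhere. This shows that $S_k(\psi'+tf,a)\subset S_k(\psi'+\delta,a)$. By lemma \ref{lem small} and \eqref{eq Siu},
$$\vol\big([\psi']_a+t[f_1]_a-t[f_2]_a\big)\le[\psi'+2\delta]_a^{n+2}.$$
The mixed intersection numbers of the nef bundles $[\psi']_a$, $[\psi'+1]_a$, $[f_1]_a$ and $[f_2]_a$ are non-negative. They are bounded independently of $\delta$, by comparison with $[\theta]_a$ and lemma \ref{lem tc}(2). The right-hand side above is therefore $[\psi']_a^{n+2}+O(\delta)$. By \eqref{eq Siu}, \eqref{eq int} and locality, the left-hand side is at least
$$[\psi']_a^{n+2}+(n+2)\,t\int f\MA(\psi)-O(t^2).$$
Letting $\delta\to0$ gives $\int f\MA(u)\le O(t)$, and we let $t\to0$. This concludes the proof of theorem \ref{theo env}.

\section{The Dirichlet problem}\label{sec Dir}
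We fix $(L,\beta)$ and $\mu$ as in theorem B, and set $q=n+3$.

\subsection{Barriers and energy}
For $a\in\R$, the metric
$$\rho_a=\beta^{\an}-a(1-\eps)=(\beta+a)^{\an}-a$$
has boundary values $\beta$. By lemma \ref{lem ample} and theorem A, there is $a_0$ such that for $a\ge a_0$ we have $\rho_a\in\CPSH(L)$ and
$$\MA(\rho_a)=m_a\delta_o,\qquad m_a=(L,\beta)^{n+1}+(n+1)\,a\,(L_\Q^n)>0.$$
We set $\rho=\rho_{a_0}$. By the first claim of lemma \ref{lem Izumi}, the elementary metrics that are at most $\beta$ on $\partial X$ have level at most some constant $b$. By \eqref{eq level}, every $\phi\in\CPSH(L)$ with $\phi\le\beta$ on $\partial X$ satisfies
\begin{equation}\label{eq upper}
\phi\le\rho_{-b}.
\end{equation}
For such $\phi$, set $M(\phi)=\max(1,\rho(o)-\phi(o))$.

\begin{lem}\label{lem Lq}
There is a constant $C$ such that $\|\phi-\rho\|_{L^q(\mu)}\le C\,M(\phi)$ for all $\phi\in\CPSH(L)$ with $\phi\le\beta$ on $\partial X$.
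\end{lem}
\begin{proof}
Replacing $\phi$ by $\rho+(\phi-\rho)/M(\phi)$, we may assume $M(\phi)=1$. Choose an elementary $\ell\le\phi$ of level at least $\rho(o)-2$. Since $\ell\le\beta$ on $\partial X$, its section has sup norm at most $e^{Bk}$, with $B$ independent of $\phi$. By lemma \ref{lem Izumi}, admissibility of $\mu$ and Hölder's inequality, $\ell-\rho$ is bounded in $L^q(\mu)$. We conclude by \eqref{eq upper}.
\end{proof}

Let $\Hc$ be the set of $\phi\in\CPSH(L)$ with boundary values $\beta$, such that $\phi\ge\rho_a$ for some $a$. It is convex. If $\phi\in\Hc$, then $\max(\phi,\psi)\in\Hc$ for every $\psi\in\CPSH(L)$ with $\psi\le\beta$ on $\partial X$. Moreover $P(\phi+f)\in\Hc$ for every $f\in\mathcal C^0_c(X^\circ)$, because $\rho_a\le\phi+f$ for large $a$.

\begin{lem}\label{lem energy}
There is a concave, non-decreasing functional $\E:\Hc\to\R$ such that
\begin{equation}\label{eq E}
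\E(\psi)-\E(\phi)=\frac1{n+2}\sum_{j=0}^{n+1}\int(\psi-\phi)\,(dd^c\psi)^j\wedge(dd^c\phi)^{n+1-j}.
\end{equation}
It satisfies
\begin{equation}\label{eq conc}
\int(\psi-\phi)\MA(\psi)\le\E(\psi)-\E(\phi)\le\int(\psi-\phi)\MA(\phi).
\end{equation}
\end{lem}
\begin{proof}
Consider first metrics equal to a fixed $\rho_a$ near $\partial X$. Their mixed measures have mass $m_a$ by \eqref{eq Stokes}. Integration by parts shows that the right-hand side of \eqref{eq E} has derivative $\MA(\psi)$ with respect to $\psi$, so it is a cocycle. Its terms are non-increasing in $j$ by corollary \ref{cor Hodge}, which gives \eqref{eq conc}.

Given finitely many elements $\phi$ of $\Hc$, choose $\rho_a$ below all of them, with $a\ge a_0$. The metrics $\max(\phi-\delta,\rho_a)$ equal $\rho_a$ near $\partial X$, and converge uniformly to $\phi$. The integrals pass to the limit, since the masses are bounded and the limiting integrands vanish on $\partial X$. So the cocycle property and \eqref{eq conc} hold on $\Hc$. Concavity and monotonicity follow from \eqref{eq conc}.
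\end{proof}

\subsection{A capacity estimate}
For $U\subset X^\circ$ open, we let $\Capa(U)$ be the supremum of $\int_U\MA(\chi)$ over all $\chi\in\CPSH(L)$ with $\rho\le\chi\le\rho+1$.

\begin{lem}\label{lem cap}
There is a constant $C$ such that $\mu(U)\le C\Capa(U)^{q/(n+1)}$ for all open $U\subset X^\circ$.
\end{lem}
\begin{proof}
By lemma \ref{lem Lq}, there is $C_1\ge\mu(X^\circ)$ such that $\int|\phi-\rho|^qd\mu\le C_1$ whenever $\phi\in\Hc$ and $\phi(o)=\rho(o)$. Let $K\subset U$ be compact with $\mu(K)>0$, and set $M=(2C_1/\mu(K))^{1/q}\ge1$. Choose $h\in\mathcal C^0_c(U)$ with $0\le h\le1$ and $h=1$ on $K$.

The envelope $\phi=P(\rho-Mh)$ lies in $\Hc$. It satisfies $\rho-M\le\phi\le\rho$, and equals $\rho-M$ on $K$. By the choice of $M$, we must have $\phi(o)<\rho(o)$. By orthogonality, the restriction of $\MA(\phi)$ to $\{\phi<\rho\}$ is carried by $\{h>0\}\subset U$. Proposition \ref{prop comp} gives
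$$m_{a_0}=\int_{\{\phi<\rho\}}\MA(\rho)\le\int_{\{\phi<\rho\}}\MA(\phi)\le\int_U\MA(\phi).$$
Taking $\chi=\rho+1+(\phi-\rho)/M$, we get $\Capa(U)\ge m_{a_0}M^{-n-1}$. We conclude by inner regularity of $\mu$.
\end{proof}

\begin{lem}\label{lem stab}
Let $B>0$. There is a constant $C$ with the following property. Let $\phi\in\Hc$, and let $\psi\in\CPSH(L)$ satisfy $\psi\le\beta$ on $\partial X$ and $|\psi-\rho|\le B$. Then for $t\ge0$ and $0<s\le1$,
$$\mu(\phi<\psi-t-s)\le C\left(\frac{\E(\max(\phi,\psi-t))-\E(\phi)}{s^{n+2}}\right)^{q/(n+1)}.$$
\end{lem}
\begin{proof}
Let $U=\{\phi<\psi-t-s\}$, let $\chi$ be as in the definition of $\Capa$, and set $\sigma=s/(4B+4)$. The metric $\theta=(1-\sigma)\psi+\sigma\chi-t-s/2$ satisfies
$$U\subset\{\phi<\theta\}\subset\{\phi<\psi-t-s/4\}.$$
By proposition \ref{prop comp},
$$\sigma^{n+1}\int_U\MA(\chi)\le\int_{\{\phi<\theta\}}\MA(\theta)\le\int_{\{\phi<\theta\}}\MA(\phi)\le\frac4s\int(\psi-t-\phi)_+\MA(\phi).$$
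By \eqref{eq E}, the last integral is at most $(n+2)\big(\E(\max(\phi,\psi-t))-\E(\phi)\big)$. We conclude by lemma \ref{lem cap}.
\end{proof}

\subsection{Proof of theorem B: existence}
We consider the concave functional on $\Hc$
$$\F(\phi)=\E(\phi)-\int(\phi-\rho)\,d\mu,$$
and show that it has a uniformly convergent maximizing sequence.

\emph{Step 1: convergence in $L^q(\mu)$.} By \eqref{eq conc} and \eqref{eq upper}, for each $a\ge a_0$ we have
$$\E(\phi)\le\E(\rho_a)+m_a(\phi(o)+a)\le C_a-m_aM(\phi).$$
Since $m_a\to\infty$, lemma \ref{lem Lq} gives $\F(\phi)\le C-M(\phi)$. So $\F$ is bounded above, and maximizing sequences are bounded in $L^q(\mu)$ after subtracting $\rho$. By Mazur's lemma and concavity, there is a maximizing sequence $(\phi_j)$ converging in $L^q(\mu)$ and $\mu$-almost everywhere to a measurable metric $u$.

\emph{Step 2: from integral to uniform bounds.} Let $\psi$ be as in lemma \ref{lem stab}, and set $\nu(t)=\mu(u<\psi-t)$. As $(\phi_j)$ is maximizing,
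$$\E(\max(\phi_j,\psi-t))-\E(\phi_j)\le\int(\psi-t-\phi_j)_+\,d\mu+o(1).$$
The right-hand side converges to $\int(\psi-t-u)_+d\mu\le\|\psi-u\|_{L^q(\mu)}\,\nu(t)^{1-1/q}$. Lemma \ref{lem stab} and Fatou's lemma give
$$\nu(t+s)\le C\,s^{-\kappa}\,\nu(t)^{\frac{n+2}{n+1}}\qquad\text{for }t\ge0,\ 0<s\le1,$$
where $\kappa=q(n+2)/(n+1)$, and $C$ depends on $\psi$ only through $B$. We iterate this with $s=2^{-i}\delta$ for $i\ge1$. Since the exponent of $\nu(t)$ is larger than $1$, for each $\delta\in(0,1]$ there is $\eta=\eta(B,\delta)>0$ such that
$$\nu(t)\le\eta\quad\Longrightarrow\quad\nu(t+\delta)=0.$$
Taking $\psi=\rho$ and $t$ large, we find $B_0\ge0$ with $u\ge\rho-B_0$ almost everywhere. Taking $t=\delta$, we find
\begin{equation}\label{eq unif}
\int(\psi-u)_+\,d\mu\le\delta\eta\quad\Longrightarrow\quad\psi\le u+2\delta\quad\mu\text{-almost everywhere}.
\end{equation}
The sequence $\max(\phi_j,\rho-B_0)$ still converges to $u$, and it is maximizing since $\E$ is non-decreasing. By \eqref{eq upper}, we may thus assume that the $\phi_j$ are uniformly bounded.

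\emph{Step 3: continuity.} Let $\mathcal S$ be the set of $\psi\in\CPSH(L)$ such that $\psi\le\beta$ on $\partial X$ and $\psi\le u$ almost everywhere, and let $\phi=\sup\mathcal S$. As $X^{\an}$ is second countable, $\phi$ is the supremum of a countable subfamily, so $\phi\le u$ almost everywhere. By \eqref{eq unif}, there are $\delta_j\to0^+$ with $\phi_j-\delta_j\in\mathcal S$. Hence $\phi$ is bounded, $\phi=\beta$ on $\partial X$, and $\phi=u$ almost everywhere. By corollary \ref{cor negl}, also $\phi^*=u$ almost everywhere.

Choose continuous metrics $g_k\le\rho_{-b}$ decreasing to $\phi^*$. By theorem \ref{theo env}, $P(g_k)\in\CPSH(L)$. We have $\phi\le P(g_k)\le g_k$, so these metrics are uniformly bounded and $\int(P(g_k)-u)_+d\mu\to0$. By \eqref{eq unif}, there are $\delta'_k\to0^+$ with $P(g_k)-\delta_k'\in\mathcal S$, and then
$$P(g_k)-\delta_k'\le\phi\le P(g_k)\qquad\text{on }X^{\an}.$$
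Thus $\phi\in\CPSH(L)$. Replacing $\phi_j$ by $\max(\phi_j,\phi-\delta_j)$, we get a maximizing sequence in $\Hc$ which converges uniformly to $\phi$.

\emph{Step 4: the equation.} Let $f\in\mathcal C^0_c(X^\circ)$, $t>0$ and $\psi_j=P(\phi_j+tf)\in\Hc$. We use in turn orthogonality, \eqref{eq conc}, and the fact that $(\phi_j)$ is maximizing:
$$t\int f\MA(\psi_j)=\int(\psi_j-\phi_j)\MA(\psi_j)\le\E(\psi_j)-\E(\phi_j)\le t\int f\,d\mu+o(1).$$
Letting $j\to\infty$ gives $\int f\MA(P(\phi+tf))\le\int f\,d\mu$. Letting $t\to0$ gives $\int f\MA(\phi)\le\int f\,d\mu$. The same holds for $-f$, so $\MA(\phi)=\mu$.

\subsection{Proof of theorem B: uniqueness}
It is enough to prove the last assertion of the theorem. Let $\phi,\psi\in\CPSH(L)$ with $\MA(\phi)\le\MA(\psi)$, and $\psi\le\phi$ on $\partial X$. For all but countably many $\delta>0$, the set $\{\phi=\psi-\delta\}$ has measure zero for $\MA(\phi)$. Fix such a $\delta$, and set $\theta=\max(\phi,\psi-\delta)$ and $u=\theta-\phi\in\V_c$. We must show that $u=0$.

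By locality $\MA(\theta)\ge\MA(\phi)$, and by \eqref{eq Stokes} equality holds. Thus
$$0=\int u\,(\MA(\theta)-\MA(\phi))=\sum_{j=0}^n\int u\,dd^cu\wedge(dd^c\theta)^j\wedge(dd^c\phi)^{n-j},$$
and each term vanishes by corollary \ref{cor Hodge}.

We claim that $\int u\,dd^cu\wedge\Theta=0$ for every product $\Theta$ of $n$ factors $dd^c\chi_i$ with $\chi_i\in\CPSH(L)$. We argue by induction on the number of $\chi_i$ different from $\phi$ and $\theta$. Write $\Theta=dd^c\chi\wedge\Theta'$, where $\chi$ is such a metric. Then
$$\int u\,dd^cu\wedge\Theta=\int u\,dd^cu\wedge dd^c\phi\wedge\Theta'+\int u\,dd^c(\chi-\phi)\wedge(dd^c\theta-dd^c\phi)\wedge\Theta'.$$
The induction hypothesis applies to $dd^c\phi\wedge\Theta'$ and $dd^c\theta\wedge\Theta'$. So the first term vanishes, and the second does too by the equality case of corollary \ref{cor Hodge}.

The same corollary now gives $\int u\,dd^cw\wedge\Theta=0$ for all such $\Theta$ and all $w\in\V$. Hence $\int u\MA(\chi)$ does not depend on $\chi\in\CPSH(L)$. For $\chi=\rho_a$ it equals $m_au(o)$, and $m_a\to\infty$, so it is zero. As $u\ge0$, the open set $\{u>0\}$ has capacity zero. By lemma \ref{lem cap}, it has measure zero for every admissible measure. It therefore contains no divisorial point and does not meet the archimedean part. By lemma \ref{lem tc}(4), it is empty. This concludes the proof of theorem B.

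\section{Arithmetic volumes}\label{sec vol}
In this section we prove theorem C, keeping the notation of section \ref{sec Dir}.

\subsection{The Green metrics}
By \eqref{eq level}, an elementary metric $\ell$ is below $\rho_{-t}$ if and only if $\ell\le\beta$ on $\partial X$ and $\ell(o)\le t$. Hence $G_t=P(\rho_{-t}+h)$ for every continuous $h\ge0$ vanishing on $\partial X\cup\{o\}$. In particular, $G_t\in\Hc$ by theorem \ref{theo env}. Choosing $h$ positive elsewhere, orthogonality gives
$$\MA(G_t)=m(t)\,\delta_o,\qquad\text{with }G_t(o)=t\text{ whenever }m(t)>0.$$
The function $m$ is continuous, since $|G_t-G_{t'}|\le|t-t'|$. For $t'<t$, inequality \eqref{eq conc} yields
$$m(t)(t-t')\le\E(G_t)-\E(G_{t'})\le m(t')(t-t').$$
Thus $m$ is the derivative of $t\mapsto\E(G_t)$.

\subsection{Proof of theorem C}
Fix $t'<t$ and an integer $a\ge\max(a_0,-t')+1$. We let $k\to\infty$ along factorials. The set $S_k(G_t,a)$ is the product, over the integers $c\in[-ka,kt]$, of the sets of sections of $kL$ with norm at most $e^{-c}$ for $k\beta$. Since these sets decrease with $c$,
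$$N(t):=\lim_k\frac{(n+2)!}{k^{n+2}}\log\#S_k(G_t,a)=(n+2)\int_{-a}^t\vol(L,\beta-\lambda)\,d\lambda.$$

The metric $G_t$ is a uniform limit of rational FS metrics $\phi_j$ whose terms have level at least $-a$. Indeed, this holds for $\rho_{a}$ by lemma \ref{lem ample}, and $\rho_a\le G_t$. We take the maximum of these approximations with approximations of $G_t$ from below, and we discard the terms of level $<-a$, which lie below $\rho_a$ by \eqref{eq level}.

By lemma \ref{lem small} and \eqref{eq Siu}, the limit defining $N(t)$ becomes $[\phi_j]_a^{n+2}$ when $G_t$ is replaced by $\phi_j$. As in the proof of orthogonality, adding $\delta$ to $\phi_j$ changes this number by $O(\delta)$, uniformly in $j$. Adding $\delta$ to $G_t$ only replaces the lower bound $-a$ by $-a-\delta$ in the integral above. By monotonicity of $S_k$, we get $[\phi_j]_a^{n+2}\to N(t)$.

Let $\phi'_j$ approximate $G_{t'}$ in the same way. Then
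$$[\phi_j]_a^{n+2}-[\phi_j']_a^{n+2}=\sum_{i=0}^{n+1}[\phi_j-\phi_j']_0\cdot[\phi_j]_a^i\cdot[\phi_j']_a^{n+1-i}.$$
Since $G_t-G_{t'}$ vanishes on $\partial X$, it is within $\delta$ of some $f\in\D_c$. For large $j$, replacing $\phi_j-\phi_j'$ by $f$ changes the sum by $O(\delta)$, by lemma \ref{lem tc}(2). We apply \eqref{eq int}, and let $j\to\infty$ and then $\delta\to0$. By \eqref{eq E}, this gives $N(t)-N(t')=(n+2)(\E(G_t)-\E(G_{t'}))$, that is,
$$\int_{t'}^t\vol(L,\beta-\lambda)\,d\lambda=\int_{t'}^tm(\lambda)\,d\lambda.$$
The first integrand is monotone and the second is continuous, so they agree everywhere. This concludes the proof of theorem C.

\end{document}
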